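\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\im}{im}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{CB}{Corollary B}
\newtheorem*{TC}{Theorem C}
\newtheorem*{CD}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}
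\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}
\title[Smoothness of automorphism group schemes]{On the smoothness of automorphism group schemes of varieties of general type and pluricanonical maps in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J50, 14L15, 14G17, 14C20}

\begin{abstract}
We prove that a smooth minimal variety $X$ of general type and dimension $n$ has no global vector fields once the characteristic exceeds $c(n)K_X^n$, where $c(n)$ is effectively computable. Thus its automorphism group scheme is smooth. The result holds also for canonical singularities of index one, and there the linear order of growth is optimal.

The proof lifts a subgroup scheme of order $p$ to a one-parameter subgroup stabilising a pluricanonical model. To control that model we bound Seshadri constants from below, which also gives effective birationality of pluricanonical maps and Matsusaka's big theorem in positive characteristic.
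\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
Let $X$ be a projective variety over an algebraically closed field $k$. Its automorphisms form a group scheme $\Aut_X$ with Lie algebra $H^0(X,T_X)$. If $X$ is smooth and of general type, then no connected algebraic group acts non-trivially on it \cite{Mat63}. In characteristic zero all group schemes are smooth, so $X$ has no vector fields. For this reason the moduli stack of canonically polarised varieties is a Deligne--Mumford stack. In characteristic $p>0$ the last two conclusions fail: there are surfaces of general type for which $\Aut_X$ is finite but not reduced \cite{Lan83,Rus84}.

One expects such examples to disappear when $p$ is large compared with the volume $K_X^n$, where $n=\dim X$. The problem is to prove this and to say how large $p$ must be. For canonically polarised surfaces, a non-effective bound follows from boundedness; see \cite{Tzi17}. The closest earlier work is that of Tziolas \cite{Tzi22}. He gives an explicit function $f$ such that a canonically polarised surface with canonical singularities, a non-zero vector field and $p>f(K_X^2)$ is unirational, with algebraic fundamental group of order at most $2$. This leaves the unirational surfaces open. In arbitrary dimension we know of no earlier bound, effective or not. We give one in every dimension.

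\begin{TA}
For each $n\geq1$ there is an effectively computable integer $c(n)$ with the following property. Let $X$ be a normal projective variety of dimension $n$ with canonical singularities, over an algebraically closed field of characteristic $p>0$. Suppose that $rK_X$ is Cartier, nef and big, where $r\geq1$. If $\Aut_X$ has a subgroup scheme of prime order $\ell$, then
\[\ell\leq c(n)\,r^nK_X^n.\]
In particular, if $p>c(n)r^nK_X^n$, then $H^0(X,T_X)=0$, the group scheme $\Aut_X$ is \'etale, and $X$ has no automorphism of order $p$.
\end{TA}

\begin{CB}
The moduli stack over $\Z$ of smooth canonically polarised varieties of dimension $n$ with $K_X^n=v$ is of finite type. It becomes a Deligne--Mumford stack after inverting the primes $p\leq c(n)v$.
\end{CB}

\begin{remarks}
(a). One may take $r=1$ if $X$ is smooth, or is a surface with canonical singularities.

(b). The linear growth cannot be improved. Example \ref{ex:surface} gives, for each odd $p$, a canonically polarised surface with canonical singularities, a non-zero vector field and $K_X^2=9p-16$. Our constant $c(n)$ is certainly far from optimal.

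(c). In characteristic zero the order of $\Aut_X$ is bounded linearly in the volume, by Hacon--M\textsuperscript{c}Kernan--Xu \cite{HMX13}. Linear bounds for abelian subgroups go back to Xiao \cite{Xia96}.
\end{remarks}

Our strategy comes from Herpel and Stewart \cite{HS16}. To prove that the normaliser of a subspace of $\mathfrak{gl}(V)$ is smooth, they treat nilpotent and toral elements of the infinitesimal normaliser separately. The former are exponentiated. The latter are lifted to cocharacters, by showing that the relevant lattice of relations among weights has the same rank modulo $p$ as over $\Z$. We do the same for the stabiliser of a pluricanonical model of $X$. A one-parameter subgroup acting non-trivially on that model would make $X$ ruled, which is impossible.

The determinant estimate of \cite{HS16} is exponential in $\dim V$. To reach a linear bound we control the rank of the lattice by counting sumsets instead, and we induct on dimension through invariant pencils. The use of lattice points to find such pencils is due to Xiao \cite{Xia96}.

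This plan needs pluricanonical maps of bounded degree, and these are supplied by our second theorem. Define integers $\gamma_n$ and $\beta_n$ for $n\geq1$ by
\begin{equation}\label{eq:constants}
\gamma_n=2(2n+4)^{n-1}\beta_1\cdots\beta_{n-1},\qquad \beta_n=2(n+1)\gamma_n+2.
\end{equation}

\begin{TC}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$, and let $b\geq\beta_n$.
\begin{enumerate}
\item If $rK_X$ is Cartier, nef and big, where $r\geq1$, then $|brK_X|$ defines a birational map.
\item Suppose that $X$ is smooth and $L$ is an ample divisor such that $L=K_X$ or $L-K_X$ is ample. Then $bL$ is very ample. In particular $b(K_X+(n+2)A)$ is very ample for every ample divisor $A$.
\end{enumerate}
\end{TC}

\begin{CD}
Let $A$ be an ample divisor on a smooth projective variety $X$ of dimension $n$ in characteristic $p>0$. Then $mA$ is very ample for some $m\geq1$ depending only on $n$, $A^n$ and $K_X\cdot A^{n-1}$, and not on $p$.
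\end{CD}

\begin{remarks}
(a). In characteristic zero Corollary D is Matsusaka's big theorem \cite{Mats72}, in the form of \cite{KM83}; for effective results there see \cite{AS95}. In positive characteristic, surfaces are treated with much better constants in \cite{Eke88,DF15}, and results for threefolds are in \cite{Kol85,Zha22}. We are not aware of an earlier proof of either statement in dimension at least four.

(b). The canonical divisor must appear with a large enough coefficient in Theorem C(ii): no uniform $m$ makes $K_X+mA$ free, even on surfaces \cite{GZZ22}.

(c). We obtain Theorem C from a lower bound for Seshadri constants (Theorem \ref{thm:sesh}). The passage from such a bound to sections follows Musta\c{t}\u{a}--Schwede \cite{MS14} and Schwede \cite{Sch14}. The device of multiplying a Frobenius trace by maximal powers of successive sections is used by Cascini--Tanaka--Xu \cite{CTX15} to cut down to a point. We cut down to a fixed subvariety of positive dimension, which allows an induction on dimension.
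\end{remarks}

\section{Notation and preliminaries}
From now on $k$ is algebraically closed of characteristic $p>0$. A \emph{variety} is an integral projective $k$-scheme, and points are closed unless called generic. The letters $q$ and $Q$ denote powers of $p$ greater than $1$. We write $F_q$ for the $q$th power absolute Frobenius, and $I^{[q]}$ for the ideal generated by the $q$th powers of the elements of $I$.

Unless otherwise stated, $X$ is a variety of dimension $n\geq1$ and $L$ is a nef and big line bundle on it. We write $L^b$ for tensor powers. By Kodaira's lemma we may fix an isomorphism $L^{a_0}\cong A(B)$ with $a_0\geq1$, $A$ ample and $B$ an effective Cartier divisor. If $L$ is ample we take $B=0$. These data restrict to any subvariety $W\not\subseteq B$. The degree $\deg W=(c_1(L)^{\dim W}\cdot W)$ of such a subvariety is a positive integer.

We use two standard facts. For any ideal sheaf $I$, some $I\otimes L^R$ is generated outside $B$ by global sections. Also
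\begin{equation}\label{eq:arr}
h^0(X,L^m)=\frac{\deg X}{n!}m^n+O(m^{n-1});
\end{equation}
see \cite[\S1.4]{Laz04}, where the proof is valid in any characteristic.

If $x$ is a smooth point of $X$, then considering monomials in local parameters gives
\begin{equation}\label{eq:pigeon}
\m_x^{(l+n-1)Q}\subseteq(\m_x^l)^{[Q]}\qquad(l\geq0).
\end{equation}
The \emph{Seshadri constant} $\varepsilon(L,x)$ is the infimum of $(L\cdot C)/\mult_xC$ over the curves $C$ through $x$. The next lemma is a form of its well-known relation to jets.

\begin{lemma}\label{lem:jets}
Let $Z$ be a finite set of smooth points of $X$ outside $B$, and let $\gamma$ be a positive integer with $\varepsilon(L,x)\geq1/\gamma$ for all $x\in Z$. There is a constant $m_0$ such that $H^0(X,L^m)$ surjects onto $L^m\otimes\cO_X/I_Z^j$ whenever $j$ is large and $m\geq|Z|\gamma j+m_0$.
\end{lemma}
\begin{proof}
Blow up $Z$, with exceptional divisor $E=\sum_{x\in Z}E_x$. Each $L^\gamma(-E_x)$ is nef, hence so is $N=L^{|Z|\gamma}(-E)$. Choose $i$ with $H=A^i(-E)$ ample. By Fujita's vanishing theorem \cite{Fuj83} there is an $h\geq1$ such that $H^1(H^h\otimes P)=0$ for every nef line bundle $P$. Taking $P=N^{j-h}\otimes L^{m'}$ with $j\geq h$ and $m'\geq0$, we obtain
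\[H^1\bigl(X,A^{ih}\otimes L^{|Z|\gamma(j-h)+m'}\otimes I_Z^j\bigr)=0.\]
So the sections of $A^{ih}\otimes L^{|Z|\gamma(j-h)+m'}$ surject onto its restriction to $\cO_X/I_Z^j$. Multiply them by the canonical section of $\cO_X(ihB)$, which is a unit along $Z$.
\end{proof}

We need a way of saying that $K_X$ is bounded by a multiple of $L$ which makes sense on singular, even non-normal, varieties.

\begin{defn}
Let $u$ be a positive integer. A \emph{trace of level $u$} for $(X,L)$ is a non-zero $\cO_X$-linear map $\varphi:F_{q*}L^{-a}\to\cO_X$, for some $q$ and some integer $a$ with $0\leq a\leq u(q-1)$.
\end{defn}

A trace is surjective on a dense open set. Composing $\varphi$ with twists of itself gives, for each power $Q$ of $q$, a trace
\[\varphi_Q:F_{Q*}L^{-a_Q}\to\cO_X,\qquad a_Q=a\,\frac{Q-1}{q-1}\leq u(Q-1).\]
The image of $\varphi_Q$ lies in that of $\varphi$, and $\varphi_Q$ is surjective wherever $\varphi$ is.

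\begin{lemma}\label{lem:traces}
Let $X$ be normal.
\begin{enumerate}
\item If $L=\cO_X(rK_X)$ is nef and big, with $r\geq1$, then $(X,L)$ has a trace of level $1$.
\item If $X$ is smooth and $L$ is as in Theorem C(ii), then for any two points there is a trace of level $1$ which is surjective at both.
\end{enumerate}
\end{lemma}
\begin{proof}
The Grothendieck trace of Frobenius gives $F_{q*}\cO_X((1-q)K_X)\to\cO_X$, which is surjective on the smooth locus. Precompose it with multiplication by a non-zero section of $L^{q-1}((1-q)K_X)$. In (i) such a section exists for large $q$, because $r=1$ or $(r-1)K_X$ is big. In (ii) this sheaf is globally generated for large $q$, so the section can be chosen not to vanish at the given points.
\end{proof}

\section{From jets to sections}
Part (ii) below is an inequality of the kind proved in \cite{KM83}. Here Frobenius gives it directly.

\begin{prop}\label{prop:sections}
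Let $\varphi$ be a trace of level $u$ for $(X,L)$. Let $U\subseteq X\setminus B$ be a non-empty smooth open set on which $\varphi$ is surjective, and let $\gamma$ be a positive integer with $\varepsilon(L,x)\geq1/\gamma$ for all $x\in U$.
\begin{enumerate}
\item If $b>u+2(n+1)\gamma$ and $x,y\in U$ (possibly equal), then $H^0(X,L^b\otimes\im\varphi)$ surjects onto $L^b\otimes\cO_X/\m_x\m_y$.
\item If $b>u+n\gamma$, then
\[(b-u-n\gamma)^n\leq\frac{n!\,h^0(X,L^b)}{\deg X}\leq(b+n\gamma)^n.\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $Q$ be a large power of $q$. Twisting $\varphi_Q$ gives a map $F_{Q*}L^{bQ-a_Q}\to L^b$ with image in $L^b\otimes\im\varphi$, and $bQ-a_Q\geq(b-u)Q$.

(i) Put $I=\m_x\m_y$ and $Z=\{x,y\}$. By (\ref{eq:pigeon}) we have $I_Z^{(n+1)Q}\subseteq I^{[Q]}$. Since $(b-u)Q\geq2\gamma(n+1)Q+Q$, Lemma \ref{lem:jets} shows that $H^0(X,L^{bQ-a_Q})$ surjects onto $L^{bQ-a_Q}\otimes\cO_X/I^{[Q]}$. As $\varphi_Q$ is $\cO_X$-linear and surjective at $x$ and $y$, it maps this quotient onto $L^b\otimes\cO_X/I$.

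(ii) Fix $x\in U$ and put $m=n\gamma Q+m_0$. By (\ref{eq:pigeon}) and Lemma \ref{lem:jets} there are sections $t_1,\dots,t_{Q^n}$ of $L^m$ mapping to a basis of $L^m\otimes\cO_X/\m_x^{[Q]}$. By Nakayama's lemma they form a basis of $F_{Q*}L^m$ at $x$, hence also at the generic point. Consider the semilinear maps
\begin{align*}
H^0(L^b)^{\oplus Q^n}&\to H^0(L^{bQ+m}),&(s_i)&\mapsto\textstyle\sum_is_i^Qt_i,\\
H^0(L^{bQ-a_Q-m})&\to H^0(L^b)^{\oplus Q^n},&s&\mapsto(\varphi_Q(t_is))_i.
\end{align*}
The first is injective because the $t_i$ are independent. The second is injective because the $t_i$ generate: if $s\neq0$ were in its kernel, then $\varphi_Q$ would vanish at the generic point. As $k$ is perfect we may compare dimensions. Divide by $Q^n$, let $Q\to\infty$, and apply (\ref{eq:arr}).
\end{proof}

\section{Restricting traces to subvarieties}
The following lemma takes the place of subadjunction. Its essential feature is that $R$ does not depend on $Q$.

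\begin{lemma}\label{lem:cut}
Let $\varphi$ be a trace for $(X,L)$. Let $W\subsetneq X$ be a subvariety, not contained in $B$, such that $\varphi$ is surjective at the generic point $\eta$ of $W$. Suppose that for each subvariety $Y$ with $W\subsetneq Y\subseteq X$ we are given a non-zero section $t_Y\in H^0(Y,L^{d_Y})$ vanishing on $W$, where $d_Y\geq1$.

Then there is a constant $R$ such that for each power $Q$ of $q$ there exist a chain $X=Y_0\supsetneq\dots\supsetneq Y_s=W$, integers $0\leq j_i<Q$ for $i<s$, and a non-zero $\cO_W$-linear map
\[\psi:F_{Q*}(L^{-\alpha}|_W)\to\cO_W,\qquad 0\leq\alpha\leq a_Q+\sum_ij_id_{Y_i}+R.\]
Moreover, suppose that $x\in W$ and that each $t_{Y_i}$ is a section of $L^{d_{Y_i}}\otimes\m_x^{o_i}\cO_{Y_i}$. Put $J=\sum j_io_i$. Then the image of $\psi$ is contained in the restriction to $W$ of $\varphi_Q(F_{Q*}(\m_x^JL^{-a_Q}))$.
\end{lemma}
\begin{proof}
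We first make some choices which do not involve $Q$. For each $Y$, consider the irreducible components of the zero locus of $t_Y$ which contain $W$, and call them the \emph{successors} of $Y$. Their ideals give the minimal primes over $(t_Y)$ in $\cO_{Y,\eta}$. So there are ideals $P_1,\dots,P_N\subseteq\cO_Y$ of successors, with repetitions allowed, such that $P_1\cdots P_N\subseteq(t_Y)$ at $\eta$. Choose $R_Y\geq0$ such that every $P_h\otimes L^{R_Y}$ is generated at $\eta$ by global sections. Only finitely many subvarieties $Y\neq W$ can be reached from $X$ by repeatedly passing to a successor. Let $R$ be the sum of the numbers $NR_Y$ over all of them.

Now fix $Q$. Suppose we have a subvariety $Y\supsetneq W$ and a non-zero $\cO_Y$-linear map
\[\theta:F_{Q*}(L^{-\alpha}|_Y)\to\cO_W.\]
At the start we take $Y=X$, and $\theta$ is $\varphi_Q$ followed by restriction to $W$. This is non-zero by the hypothesis at $\eta$. For a section $t$ of a power of $L|_Y$, write $\theta t$ for the map $f\mapsto\theta(tf)$. Say that $\theta$ \emph{kills} an ideal $I$ if it vanishes on $F_{Q*}(IL^{-\alpha}|_Y)$. Since $W$ is integral, this can be tested at $\eta$.

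Put $t=t_Y$. In local trivialisations $\theta(t^Qf)=t\,\theta(f)=0$, because $t$ vanishes on $W$. So there is a largest $j<Q$ with $\theta'=\theta t^j\neq0$. Then $\theta'$ kills $(t)$, and hence $P_1\cdots P_N$. Let $h\geq1$ be least such that $\theta'$ kills $P_1\cdots P_h$. The ideal $P_1\cdots P_{h-1}$ is not killed, and it is generated at $\eta$ by products $g=g_1\cdots g_{h-1}$ with $g_i\in H^0(Y,P_i\otimes L^{R_Y})$. Thus $\theta'g\neq0$ for one such product, while $\theta'g$ kills $P_h$.

Therefore $\theta'g$ factors through a non-zero map
\[F_{Q*}(L^{-\alpha'}|_{Y'})\to\cO_W,\qquad\alpha'=\alpha+jd_Y+(h-1)R_Y,\]
where $Y'$ is the successor defined by $P_h$. Repeating this step until we reach $W$ produces the chain and the map $\psi$.

By construction, near any $x\in W$ we have $\psi(f|_W)=\varphi_Q\bigl(\tilde g\prod_i\tilde t_i^{\,j_i}f\bigr)|_W$. Here $\tilde t_i$ is any local lift of $t_{Y_i}$ to $X$, and $\tilde g$ is a product of local lifts of the sections $g$. Choosing $\tilde t_i$ in $\m_x^{o_i}$ gives the last assertion.
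\end{proof}

\section{Seshadri constants: Proof of Theorem C}

\begin{theorem}\label{thm:sesh}
Let $\varphi$ be a trace of level $u$ for $(X,L)$, and let $x\notin B$ be a smooth point of $X$ at which $\varphi$ is surjective. Then $\varepsilon(L,x)\geq1/(u\gamma_n)$.
\end{theorem}
\begin{proof}
We argue by induction on $n$. For a subvariety $W\ni x$ of positive dimension put
\[\mu(W)=\sup\{o/d:\ d\geq1,\ o\geq0,\ H^0(W,L^d\otimes\m_x^o\cO_W)\neq0\}.\]
Let $r_n=2$, and let $r_w=(2n+4)\beta_wr_{w+1}$ for $1\leq w<n$, so that $r_1=\gamma_n$. We claim that
\begin{equation}\label{eq:claim}
\mu(W)>1/(ur_w)\qquad\text{whenever }\dim W=w.
\end{equation}
This implies the theorem. Indeed, a non-zero section of $L^d\otimes\m_x^o\cO_C$ on a curve $C$ has at least $o\mult_xC$ zeros on the normalisation, so $(L\cdot C)/\mult_xC\geq\mu(C)$.

We prove (\ref{eq:claim}) by descending induction on $w$. Since $x$ is smooth and $\deg X\geq1$, counting conditions and using (\ref{eq:arr}) gives $\mu(X)\geq1$. This settles $w=n$. Now let $\dim W=w<n$, and put $r=r_{w+1}$. We may assume $\mu(W)\leq1/(ur)$.

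Each $Y\supsetneq W$ has $\mu(Y)>1/(ur)$. So we can choose a non-zero section $t_Y$ of $L^{d_Y}\otimes\m_x^{o_Y}\cO_Y$ with $1\leq d_Y<ur\,o_Y$. By our assumption on $\mu(W)$, it vanishes on $W$. Apply Lemma \ref{lem:cut} with $Q-1\geq R$. We obtain a non-zero map $\psi$ and an integer $J=\sum j_io_{Y_i}$ such that
\[\alpha\leq(u+1)(Q-1)+urJ.\]
Put $l=\max(0,\lfloor J/Q\rfloor-n+1)$ and $l'=\max(l,1)$. Then (\ref{eq:pigeon}) gives $\m_x^J\subseteq(\m_x^l)^{[Q]}$, so the last part of the lemma shows that
\begin{equation}\label{eq:image}
\im\psi\subseteq\m_x^l\cO_W.
\end{equation}
On the other hand $J<(l+n)Q\leq2(l+n)(Q-1)$, and $u+1\leq ur$. Hence
\[\alpha\leq ur\bigl(1+2(l+n)\bigr)(Q-1)\leq u'(Q-1),\qquad\text{where }u'=(2n+3)\,url'.\]
Thus $\psi$ is a trace of level $u'$ for $(W,L|_W)$.

By the theorem in dimension $w$, we have $\varepsilon(L|_W,y)\geq1/(u'\gamma_w)$ for all $y$ in a dense open subset of $W$. Put $b=u'\beta_w$, so that $b>u'+2(w+1)u'\gamma_w$. Proposition \ref{prop:sections}(i), applied on $W$ with the two points equal, gives
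\[h^0(W,L^b\otimes\im\psi)\geq w+1\geq2.\]
If $l\geq1$, all these sections lie in $\m_x^l\cO_W$ by (\ref{eq:image}). If $l=0$, some non-zero one vanishes at $x$. In either case
\[\mu(W)\geq\frac{l'}{b}=\frac1{(2n+3)\beta_w\,ur}>\frac1{ur_w},\]
which proves (\ref{eq:claim}).
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{lem:traces} and Theorem \ref{thm:sesh} we may apply Proposition \ref{prop:sections}(i) with $u=1$ and $\gamma=\gamma_n$. In case (i), the system $|brK_X|$ defines an injective unramified morphism on a dense open set, so it is birational. In case (ii) we have $B=0$ and the two points are arbitrary, so $bL$ is very ample. Finally, $K_X+(n+1)A$ is nef by Mori's cone theorem \cite[Thm.~1.24]{KM98}, so we may take $L=K_X+(n+2)A$.
\end{proof}

\begin{proof}[Proof of Corollary D]
Put $b=\beta_n$, $L_0=K_X+(n+2)A$ and $L_1=L_0+A$. By Theorem C the four divisors $bL_i$ and $(b+1)L_i$ are very ample, and $A$ is an integral combination of them with fixed coefficients. For $M$ ample, the Hodge inequality gives $M^n\leq(M\cdot A^{n-1})^n/(A^n)^{n-1}$. So the self-intersections of these four divisors and of their sum are bounded in terms of the given data. By Proposition \ref{prop:sections}(ii), so are the dimensions of their linear systems.

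Hence $X$ embeds with bounded degree in $(\PP^N)^4$ for a bounded $N$, and $\cO_X(A)$ is the restriction of a fixed line bundle. Subvarieties of bounded degree in a projective scheme over $\Z$ form a bounded family \cite[XIII, Cor.~6.11]{SGA6}. Thus all our pairs $(X,A)$ occur as geometric fibres of one projective family with a line bundle, over a base of finite type over $\Z$. Over the open set where this line bundle is ample on the fibres, some power of it is relatively very ample.
\end{proof}

\section{On exponentiation and the lifting of tori}\label{sec:lift}
In this section and the next, $G$ is a group scheme of prime order $\ell$ acting on $X$, and $L$ is $G$-linearised. Thus $G$ is $\mu_\ell$, $\alpha_p$ or $\Z/p$. Put $V=H^0(X,L)$. We assume that the rational map $\iota:X\dashrightarrow\PP(V^*)$ is an injective unramified morphism on a dense open set $U_0\subseteq X\setminus B$. For a subvariety $W$ meeting $U_0$, let $W'$ be the closure of $\iota(W\cap U_0)$; it is birational to $W$. Let $V_W$ be the image of $V$ in $H^0(W,L)$.

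We define a countable set $\cG$ of one-parameter subgroups of $\GL(V)$. If $G=\mu_\ell$, fix a basis of $V$ consisting of weight vectors, and let $\cG$ be the set of cocharacters of the corresponding diagonal torus. If $G=\alpha_p$, let $\delta$ span $\Lie G$. If $G=\Z/p$, let $\delta=g-1$ for a generator $g$. In these two cases $\delta^p=0$ on every $G$-module, and $\ker\delta$ is the space of invariants. Then $\cG$ consists of the single homomorphism $\Ga\to\GL(V)$ given respectively by
\[t\mapsto\sum_{i<p}\frac{t^i}{i!}\delta^i\qquad\text{or}\qquad t\mapsto\sum_{i<p}\binom ti\delta^i.\]
Call $W$ \emph{integrable} if some member of $\cG$ stabilises $W'$ and acts non-trivially on it.

A $G$-stable subvariety $W$ meeting $U_0$ has an \emph{invariant pencil of degree $b$} if $H^0(W,L^b)$ contains two linearly independent vectors on which $G$ acts by the same character. Multiplying by an eigenvector in $V_W$ then gives such a pencil in every higher degree. We show that $W$ is integrable if it has no invariant pencil of a certain bounded degree.

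\begin{lemma}\label{lem:exp}
Let $G=\alpha_p$ or $\Z/p$, and let $W$ be a $G$-stable subvariety of positive dimension meeting $U_0$. If $W$ has no invariant pencil of degree $2$, then $W$ is integrable.
\end{lemma}
\begin{proof}
The kernel of $\delta$ is one-dimensional on both $V_W$ and $H^0(W,L^2)$. So $V_W$ is a single Jordan block, of size $e$ with $2\leq e\leq p$. Choose $s_0,s_1\in V_W$ with $\delta s_1=s_0\neq0$ and $\delta s_0=0$. Put $z=s_1/s_0\in k(W)$. On $k[z]$ the operator $\delta$ is $d/dz$ or $f(z)\mapsto f(z+1)-f(z)$. Either way it lowers the degree of a non-constant polynomial of degree less than $p$ by exactly one.

We claim that $s_0z^i\in V_W$ for all $i<e$. Let $2\leq i<e$, and assume the claim for smaller exponents. Then $s_0^2,s_0^2z,\dots,s_0^2z^i$ lie in $H^0(W,L^2)$ and are killed by $\delta^{i+1}$. The kernel of $\delta^{i+1}$ has dimension at most $i+1$, so they span it. Take $s\in V_W$ with $\delta^is\neq0=\delta^{i+1}s$. Then $s_0s$ lies in this kernel, so $s=s_0f(z)$ for a polynomial $f$, of degree exactly $i$. The claim follows.

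Thus $V_W=\{s_0f(z):\deg f<e\}$, and $W'$ is a rational normal curve in $\PP(V_W^*)$. By Taylor's or Newton's formula, the member of $\cG$ acts on the quotient $V_W$ of $V$ by $f(z)\mapsto f(z+t)$. So it stabilises $W'$ and acts non-trivially on it.
\end{proof}

For tori we need an inequality in the style of Freiman's lemma. Sharper versions are in \cite{MR10}; we include the short proof. We write $j\cA$ for the $j$-fold sumset of $\cA$.

\begin{lemma}\label{lem:sumset}
Let $\cA$ be a set of $N$ points in a real vector space, whose affine span has dimension at least $d\geq1$. Then $|j\cA|\geq(N-d)\binom{j-1}{d}$ for all $j\geq1$.
\end{lemma}
\begin{proof}
After a general linear projection we may assume that $\cA$ affinely spans $\R^d$. We show by induction on $N$ that there are $N-d$ simplices of dimension $d$ with vertices in $\cA$ and disjoint interiors. A $d$-simplex $\sigma$ of least volume with vertices in $\cA$ contains no further point of $\cA$. If $N>d+1$, the convex hull of $\cA$ therefore has a vertex $a\notin\sigma$. The set $\cA\setminus\{a\}$ still spans $\R^d$, and $a$ lies strictly beyond some facet of its convex hull. Joining $a$ to $d$ affinely independent points of $\cA$ on that facet gives one more simplex.

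For each of these simplices $\tau$, the sums of $j$ vertices which use every vertex give $\binom{j-1}{d}$ points of $j\cA$ in the interior of the dilate of $\tau$ by $j$. These interiors are disjoint.
\end{proof}

For $w,u\geq1$, let $j(w)$ be the least integer $j\geq2$ with $\binom{j-1}{w+1}>(w+2)(4j)^w$, and put
\[b(w,u)=2u(1+w\gamma_w)\,j(w).\]

\begin{lemma}\label{lem:torus}
Let $G=\mu_\ell$, and let $W$ be a $G$-stable subvariety of dimension $w\geq1$ meeting $U_0$. Suppose that $(W,L|_W)$ has a trace of level $u$. If $W$ has no invariant pencil of degree $b(w,u)$, then $W$ is integrable.
\end{lemma}
\begin{proof}
Put $j=j(w)$, $b_1=2u(1+w\gamma_w)$ and $N=h^0(W,L^{b_1})$. By Theorem \ref{thm:sesh} we may use Proposition \ref{prop:sections}(ii) with $\gamma=u\gamma_w$. This gives
\begin{equation}\label{eq:doubling}
h^0(W,L^{jb_1})\leq(2jb_1)^w\frac{\deg W}{w!}=(4j)^w\Bigl(\frac{b_1}2\Bigr)^w\frac{\deg W}{w!}\leq(4j)^wN.
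\end{equation}
Let $s_1,\dots,s_N$ be a basis of $H^0(W,L^{b_1})$ consisting of weight vectors. Let $\cA$ be the set of the $N$ distinct classes of the $s_i/s_1$ in the torsion-free group $k(W)^\times/k^\times$, and let $\Lambda$ be the lattice they generate.

By hypothesis, non-proportional monomials of degree $j$ in the $s_i$ have different weights modulo $\ell$. So they are linearly independent, and $h^0(W,L^{jb_1})\geq|j\cA|$. If $\Lambda$ had rank at least $w+1$, then $N\geq w+2$, and Lemma \ref{lem:sumset} would give
\[|j\cA|\geq(N-w-1)\binom{j-1}{w+1}\geq\frac N{w+2}\binom{j-1}{w+1}>(4j)^wN.\]
This contradicts (\ref{eq:doubling}). Hence $\Lambda$ has rank at most $w$.

Let $v_0,\dots,v_m$ be the members of the fixed basis of $V$ which do not vanish on $W$. The weight spaces of $H^0(W,L^{b_1})$ have dimension at most one, so each $v_iv_0^{b_1-1}$ is proportional to some $s_h$. Thus the class of $v_i/v_0$ lies in $\Lambda$. Choose functions $z_1,\dots,z_\rho$ representing a basis of $\Lambda$. Then $v_i/v_0=c_iz^{e_i}$ with $c_i\in k^\times$ and $e_i\in\Z^\rho$. These ratios generate $k(W)$ and $\rho\leq w$, so $\rho=w$ and the $z_h$ are algebraically independent.

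Therefore $W'$ is the closure of the image of $\Gm^w$ under $z\mapsto[c_0z^{e_0}:\dots:c_mz^{e_m}:0:\dots:0]$. Take a homomorphism $\lambda:\Z^w\to\Z$ which is not constant on the $e_i$. The diagonal cocharacter scaling $v_i$ by $t^{\lambda(e_i)}$ and fixing the other basis vectors stabilises $W'$ and acts non-trivially on it.
\end{proof}

\section{Invariant pencils and the proof of Theorem A}
We keep the notation of \S\ref{sec:lift}. Define $C(0,u)=1$ and
\[C(w,u)=b\cdot C(w-1,u+b+1),\qquad\text{where }b=b(w,u).\]

\begin{prop}\label{prop:integrable}
Assume that $k$ is uncountable. Let $W$ be a $G$-stable subvariety of dimension $w\geq1$ meeting $U_0$, on which $G$ acts non-trivially. Suppose that $(W,L|_W)$ has a trace of level $u$ and that $\ell>C(w,u)\deg W$. Then $W$ is integrable.
\end{prop}
\begin{proof}
We use induction on $w$. Put $b=b(w,u)$. By Lemmas \ref{lem:exp} and \ref{lem:torus} we may assume that $W$ has an invariant pencil $\langle s,s'\rangle$ of degree $b$. Then $f=s/s'$ is a non-constant $G$-invariant rational function.

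The fixed-point subscheme $W^G$ is not all of $W$, and $W$ is reduced. So there is a dense smooth open set $W^\circ\subseteq W\cap U_0$, disjoint from $W^G$, on which $s'$ has no zeros and the trace is surjective. For all but finitely many $\lambda\in k$, the fibre of $f|_{W^\circ}$ over $\lambda$ is non-empty. Let $W_\lambda$ be the closure of one of its components. These are pairwise distinct prime divisors on $W$. The zero scheme of $s-\lambda s'$ is $G$-stable. Its associated cycle has degree $b\deg W$, and every component has non-negative degree because $L$ is nef. If $\nu$ is the multiplicity of $W_\lambda$ in this cycle, then
\begin{equation}\label{eq:degree}
\nu\leq\nu\deg W_\lambda\leq b\deg W<\ell.
\end{equation}

We claim that $W_\lambda$ is $G$-stable. If $G$ is \'etale and $W_\lambda$ is not stable, then its $\ell$ translates are distinct components of that cycle, each of positive degree. This contradicts $b\deg W<\ell$. If $G$ is infinitesimal, then $\ell=p$, and we must show that the derivation $D$ given by a generator of $\Lie G$ preserves the ideal of $W_\lambda$. This can be checked in the discrete valuation ring of $W$ at $W_\lambda$. There $f-\lambda=h\pi^\nu$ with $h$ a unit and $\pi$ a uniformiser, and
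\[0=Df=\pi^\nu Dh+\nu h\pi^{\nu-1}D\pi.\]
Since $0<\nu<p$ by (\ref{eq:degree}), we get $D\pi\in(\pi)$. This proves the claim.

As $W_\lambda\not\subseteq W^G$, the action of $G$ on $W_\lambda$ is non-trivial. In particular $W_\lambda$ is not a point. So this situation does not arise when $w=1$, which starts the induction.

Now apply Lemma \ref{lem:cut} to the divisor $W_\lambda\subset W$ and the section $s-\lambda s'$. The chain has a single step, so $\alpha\leq(u+b)(Q-1)+R$. Taking $Q-1\geq R$ gives a trace of level $u+b+1$ on $W_\lambda$. By (\ref{eq:degree}),
\[\ell>C(w,u)\deg W\geq C(w-1,u+b+1)\deg W_\lambda.\]
Thus each $W_\lambda$ is integrable, by induction. There are uncountably many $\lambda$ and $\cG$ is countable, so a single member of $\cG$ stabilises infinitely many of the $W'_\lambda$ and acts non-trivially on them. Their union is dense in $W'$, so $W$ is integrable.
\end{proof}

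\begin{proof}[Proof of Theorem A]
Put $c(n)=\beta_n^n\,C(n,1)$. Suppose that $G\subseteq\Aut_X$ has prime order $\ell>c(n)r^nK_X^n$. Let $L=\cO_X(\beta_nrK_X)$. It is naturally $G$-linearised, being the direct image of a power of the canonical bundle of the smooth locus. By the proof of Theorem C(i) we are in the situation of \S\ref{sec:lift}. By Lemma \ref{lem:traces} there is a trace of level $1$, and $\ell>C(n,1)\deg X$.

The variety $X'$ and the members of $\cG$ are defined over $k$. So in order to show that $X$ is integrable, we may extend $k$ to an uncountable algebraically closed field, where the preceding statements still hold. Proposition \ref{prop:integrable} now shows that $\Ga$ or $\Gm$ acts non-trivially on $X'$.

In any characteristic, a variety with a non-trivial action of $\Ga$ or $\Gm$ is birational to a product with $\PP^1$; see \cite{Mat63,Pop16}. Hence there is a birational map $\pi:Y\times\PP^1\dashrightarrow X$ with $Y$ smooth and quasi-projective. Its locus of indeterminacy has codimension at least two, so after shrinking $Y$ it is a morphism. Since $X$ has canonical singularities, $K_{Y\times\PP^1}-\pi^*K_X$ is effective. On a general fibre $\Phi\cong\PP^1$ we obtain $\pi^*K_X\cdot\Phi\leq-2$. This contradicts the nefness of $K_X$, and proves the bound on $\ell$.

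Finally, suppose $H^0(X,T_X)\neq0$. This finite-dimensional restricted Lie algebra then contains a non-zero $D$ with $D^p=0$ or $D^p=D$. Such an element determines a subgroup scheme $\alpha_p$ or $\mu_p$ of $\Aut_X$ \cite[II, \S7]{DG70}, so $p\leq c(n)r^nK_X^n$. The same inequality holds if $X$ has an automorphism of order $p$.
\end{proof}

\begin{proof}[Proof of Corollary B]
It is standard that the stack is algebraic and locally of finite type over $\Z$. Its points of positive characteristic lie in one bounded family, by the proof of Corollary D with $A=K_X$. The same holds in characteristic zero by \cite{Mats72,KM83}. So the stack is of finite type. Away from the primes $p\leq c(n)v$, all automorphism group schemes of geometric points are \'etale by Theorem A. The diagonal is therefore unramified there, which is the criterion for a Deligne--Mumford stack.
\end{proof}

\section{Examples}
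We finish by showing that the bound in Theorem A has the right order of growth, first for vector fields and then for automorphisms of order $p$.

\begin{example}\label{ex:surface}
Let $p\geq3$, and let $f,g$ span a Lefschetz pencil of plane quartics; such pencils exist by \cite[XVII]{SGA7}. Define
\[S=\{x_0^pf+x_1^pg=0\}\subset\PP^1\times\PP^2.\]
Above a base point of the pencil, $f$ and $g$ are local coordinates on $\PP^2$, so $S$ is smooth there. Elsewhere $S$ has local equation $z^p=-f/g$ or $z^p=-g/f$. It is therefore singular only above the nodes of members of the pencil, where it has rational double points of type $A_{p-1}$. By adjunction $\omega_S=\cO_S(p-2,1)$, which is ample, and
\[K_S^2=p+8(p-2)=9p-16.\]
Scaling $x_0$ gives a non-trivial action of $\mu_p$ on $S$, so $H^0(S,T_S)\neq0$. The product of $S$ with $n-2$ curves of genus $2$ is an $n$-dimensional example with $r=1$ and volume $2^{n-3}n!\,(9p-16)$.
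\end{example}

\begin{example}
For $p\geq5$, the smooth projective model of $y^2=x^p-x$ has canonical degree $p-3$ and an automorphism of order $p$. Taking products with curves of genus $2$ shows that the bound on $\ell$ in Theorem A must be at least linear in the volume even for smooth $X$. We do not know whether, for smooth $X$, vector fields already vanish under a sublinear bound on $p$.
\end{example}

\end{document}
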